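\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\MP}{\mathrm{MP}}
\newcommand{\Est}{\mathrm{Est}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\hO}{\widehat O}

\title{Polynomially Faster Viterbi and Forward Algorithms\\ via Shortcuts and Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a hidden Markov model with $n$ states and a sequence of $N$ observations, the \emph{decoding problem} is to find the most probable sequence of hidden states, and the \emph{likelihood problem} is to compute the probability of the observations. The Viterbi algorithm and the forward algorithm solve these problems in $O(Nn^2)$ time. For $N$ polynomial in $n$, the published worst-case improvements save only subpolynomial factors.

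Our first contribution is a reduction from decoding to min-plus product. If the product takes $O(n^{3-\delta})$ time, then exact decoding with arbitrary real log-probabilities takes $O(Nn^2/\min\{N,n\}^{\delta^2/(2+2\delta)})$ expected time. With the min-plus algorithm of Alman and Vassilevska Williams, this is an unconditional polynomial speedup of the Viterbi algorithm on dense models.

Our second contribution is a randomized algorithm for the likelihood problem. When the probabilities are $B$-bit fixed-point numbers and $N\ge n$, it computes the likelihood and all posterior marginals to relative error $2^{-B}$ in time $Nn^{1.921+o(1)}\poly(B,\log N)$. The saving is polynomial whenever $N=n^{\Omega(1)}$ and $B$ is polylogarithmic. No positivity, mixing or rank assumption is made.

Both algorithms build on the combination of shortcuts with rectangular matrix products that Elkin and Trehan~\cite{ET24} used for multi-source reachability.
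\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Our Results for Decoding}
A \emph{hidden Markov model} (HMM) is a Markov chain on the states $[n]=\{1,\ldots,n\}$ that emits a random symbol after each transition. The distribution of the symbol depends on the state just entered, and only the symbols are observed. Fix a sequence of $N$ observations over any alphabet. Let $C[x,y]$ be the negative logarithm of the probability of moving from $x$ to $y$. Define $c_i(y)$ in the same way from the probability that $y$ emits the $i$th observation, and $d_0$ from the initial distribution. The \emph{decoding problem} amounts to evaluating the recurrence
\begin{equation}\label{eq:viterbi}
 d_{i+1}(y)=c_{i+1}(y)+\min_{x\in[n]}\{d_i(x)+C[x,y]\},\qquad 0\le i<N.
\end{equation}
A most probable state sequence is then found by backtracking in $O(Nn)$ time.

Direct evaluation is the Viterbi algorithm~\cite{Vit67}, which takes $O(Nn^2)$ time. Logarithmic factors were saved by Lifshits et al.~\cite{LMWZ09}, for long sequences over small alphabets, and by Cairo, Farina and Rizzi~\cite{CFR16}, after preprocessing the model. Backurs and Tzamos~\cite{BT17} saved a factor of $2^{\Omega(\sqrt{\log n})}$ when $C$ has few distinct entries. They also proved that a polynomial saving in general would give a truly subcubic algorithm for all-pairs shortest paths (APSP).

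Alman and Vassilevska Williams~\cite{AV26} recently found truly subcubic algorithms for APSP and min-plus product. These do not apply directly to~\eqref{eq:viterbi}, which is a chain of matrix--vector products, each waiting for the result of its predecessor. The algorithms of~\cite{CFR16,BT17} treat the chain as an instance of \emph{online} matrix--vector multiplication, for which no polynomial saving is known.

We prove the converse of the implication of Backurs and Tzamos. Write $\mu=\min\{N,n\}$. An $O(n^{3-\delta})$-time algorithm for min-plus product yields a Las Vegas decoding algorithm with expected running time
\[
 O\bigl(Nn^2/\mu^{\delta^2/(2+2\delta)}\bigr)
\]
(Theorem~\ref{thm:viterbi}). By~\cite{AV26} one may take $\delta=0.002$, so the Viterbi algorithm is not optimal in the exponent. The saving for arbitrary real costs is very small, about $\mu^{2\cdot10^{-6}}$. It is much larger in the special case studied in~\cite{BT17}. If $C$ has $K$ distinct entries and $N\ge n$, our running time is $\hO(KNn^{1.921})$, with no restriction on the emission costs (Theorem~\ref{thm:few}). Here and below $\hO$ hides factors of $n^{o(1)}$ and $\poly(\log N)$.

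\subsection{Our Results for Likelihood}
Let $A$ be the transition matrix, let $e_i(y)$ be the probability that $y$ emits the $i$th observation, and let $\alpha_0$ be the initial distribution. The \emph{forward vectors} are given by
\begin{equation}\label{eq:forward}
 \alpha_{i+1}(y)=e_{i+1}(y)\cdot\sum_{x\in[n]}\alpha_i(x)A[x,y],\qquad 0\le i<N.
\end{equation}
The likelihood of the observations is $\sum_y\alpha_N(y)$. A second evaluation in the reverse direction gives the posterior distribution of every hidden state. These are the forward and forward--backward algorithms~\cite{Rab89}, and they use $O(Nn^2)$ arithmetic operations. We know of no published polynomial improvement for general models, even for approximating the likelihood within a constant factor.

Suppose that the input probabilities are $B$-bit fixed-point numbers. We compute \emph{every entry of every forward vector} to relative error $2^{-B}$, with high probability, in time
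\[
 \hO\bigl(Nn^2/\mu^{(3-\omega)^2/(14-2\omega)}\bigr)\cdot\poly(B),
\]
where $\omega$ is the matrix multiplication exponent (Theorem~\ref{thm:forward}). With the current bounds for rectangular products the time is $\hO(Nn^{1.921})\cdot\poly(B)$ for $N\ge n$. Table~\ref{tab:exponents} lists the exponents for several lengths. The guarantee covers entries that are exponentially small compared with the rest of their vector. Such entries cannot be discarded, since later observations may rule out all the other states.

Merely deciding whether the likelihood is nonzero is equivalent to the acceptance problem for nondeterministic finite automata, for which Bringmann et al.~\cite{BGKL24} conjectured the textbook bound to be optimal. Any result like ours must therefore contradict the dense case of that conjecture. This Boolean special case is not the subject of the paper. Our contributions are the two weighted problems. The improvements concern dense models, and for $O(n)$ transitions a polynomial improvement would refute the Strong Exponential Time Hypothesis (see~\cite{BGKL24}).

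\subsection{Our Techniques}
Elkin and Trehan~\cite{ET24} observed that one rectangular product advances many searches by one hop, and that shortcuts reduce the number of products that must be performed in sequence. They balance the cost of building the shortcuts against the cost of these products. They also observe that building the shortcuts is itself a multi-source problem.

We apply this scheme to the \emph{trellis}, the layered graph with one copy of $[n]$ for each time step. There is now only one search, but all layers use the same transition matrix, so the rows of a rectangular product can belong to different \emph{times}. We cut the trellis into blocks of $L$ layers and sample a few states in each layer. We then build weighted shortcuts from the first layer of each block to the samples in that block. This is a multi-source computation with hop-bound $L$, and $L$ rectangular products perform it for all blocks together.

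When the search reaches a block, the shortcuts reveal its future values at the sampled states. For each state $y$ in each layer of the block, these values give a threshold that few of the $n$ transitions into $y$ will beat. The thresholds are known in advance, so one round of rectangular products can build an index of them for the entire block. The search uses the index to find the transitions that beat their thresholds. This suffices for decoding.

For sums, the transitions below the threshold may carry nearly all the mass. However, each of them carries only a small fraction, so sampling estimates their total to within a factor $1\pm O(1/L)$. This is enough to cross one block with constant relative error, which is far from enough for $N/L$ blocks. We therefore cross each block repeatedly. Once a tentative trajectory is known, rectangular products multiply all its vectors by $A$ to high precision. The next pass needs sampling only for the \emph{difference} between the new trajectory and the old one. The error decreases geometrically with the number of passes.

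\textbf{Related Work.}
Shortcuts through sampled vertices go back to Ullman and Yannakakis~\cite{UY91}. Elkin and Neiman~\cite{EN22} combined hopsets with rectangular products in undirected graphs. Multi-source reachability itself has since been solved in the time of one rectangular product~\cite{KP26,SXY26}. Chistikov et al.~\cite{CPRM26} study the evaluation of weighted automata over finite fields, to which our method does not apply.

We use several known tools. Bounding the number of elements that beat a random sample is standard~\cite{CS89}, and Larsen and Williams~\cite{LW17} use sampling to reach a sparse case of online Boolean products. Lemmas~\ref{lem:first} and~\ref{lem:float} use the bucketing method familiar from max-min products~\cite{DP09}. Summing the largest terms and sampling the others appears in~\cite{MLE17}. Our correction step has the form of the parareal iteration~\cite{LMT01}, with a random coarse solver as in sequential Monte Carlo~\cite{Hal62} and variance-reduced value iteration~\cite{SWWY18}.

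\section{Preliminaries}
\textbf{Trellis Notation.}
The trellis has vertices $(i,x)$ for $0\le i\le N$ and $x\in[n]$, and all edges from layer $i$ to layer $i+1$. Our algorithms have three positive integer parameters: a block length $L\le N$, a sample parameter $X$, and a group size $g\le n$. We assume that $L$ divides $N$, which costs at most a factor of two in dummy observations. For $s=0,L,\ldots,N-L$, layers $s,\ldots,s+L$ form a \emph{block} with \emph{entry layer} $s$. For $i<N$, put $s(i)=L\lfloor i/L\rfloor$.

\begin{definition}
Fix a partition of $[n]$ into $\lceil n/g\rceil$ \emph{groups} of size at most $g$, and let $J(y)$ be the group of $y$. A \emph{tile} is a pair $(x,J)$ of a state and a group. It represents the transitions from $x$ to the states of $J$.
\end{definition}

\textbf{Matrix Notation.}
Vectors are rows, inequalities between vectors are entrywise, and $\circ$ is the entrywise product.

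\textbf{Models of Computation.}
For decoding we use a RAM that can add, subtract and compare real costs in unit time. For likelihood we use a word RAM and account for the precision of all numbers. A \emph{$q$-bit float} is an integer with at most $q$ significant bits, stored as a signed mantissa and an exponent. An addition, subtraction or multiplication of floats has relative error $O(2^{-q})$. An approximation with a relative error guarantee is exactly zero when the true value is zero.

\subsection{Matrix Multiplication and Min-Plus Product}
The min-plus product of $U$ and $V$ has entries $\min_x\{U[j,x]+V[x,y]\}$. Let $\MP(n_1,n_2,n_3)$ be the expected time to compute it for real matrices of dimensions $n_1\times n_2$ and $n_2\times n_3$.

\begin{theorem}[\cite{AV26}]\label{thm:av}
A Las Vegas algorithm computes the min-plus product of two real $n\times n$ matrices in $O(n^{2.998})$ expected time. Its only operations on reals are additions, subtractions and comparisons.
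\end{theorem}

If $\MP(n,n,n)=O(n^{3-\delta})$, then cutting the matrices into squares gives
\begin{equation}\label{eq:squares}
 \MP(n_1,n_2,n_3)=O\bigl(n_1n_2n_3/\min\{n_1,n_2,n_3\}^{\delta}\bigr).
\end{equation}

Let $\MM(n_1,n_2,n_3)$ be the cost of the ordinary product of integer matrices of these dimensions, including reading and writing them. We write $\MM(n^a,n^b,n^c)=n^{\omega(a,b,c)+o(1)}$, with exponents taken in characteristic zero. The function $\omega(a,b,c)$ is symmetric. Put $\omega(r)=\omega(r,1,1)$ and $\omega=\omega(1)$. As usual for recursive bilinear algorithms, $O(q)$-bit entries increase the time by a factor of $\poly(q)$, provided $q\ge\log(n_1n_2n_3)$. The analogue of~\eqref{eq:squares} holds for $\MM$ with $\delta=3-\omega-o(1)$.

\begin{theorem}[\cite{Ope26}; Theorem 1.1 and Corollary 1.2 of~\cite{Uzn26}]\label{thm:mm}
We have $\omega\le9/4$. Moreover, $\omega(r)=2$ for $0\le r\le1/2$, and $\omega(r)\le1+r+1/(4r)$ for $r\ge1/2$. If $a\ge b\ge c>0$ and $c\le ab/(a+b)$, then $\omega(a,b,c)=a+b$.
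\end{theorem}

Theorem~\ref{thm:mm} affects only the size of our savings. Any bound $\omega<3$ suffices to make them polynomial. Define
\begin{equation}\label{eq:P}
 P(n_1,n_2,n_3)=\min_{t\in\{1,2,\ldots\}}\bigl\{\MM(tn_1,n_2,n_3)+n_1n_2n_3/t\bigr\}.
\end{equation}

\begin{lemma}\label{lem:first}
Let $V$ be a Boolean $n_2\times n_3$ matrix, and suppose that $n_1$ linear orders of $[n_2]$ are given. In time $\hO(P(n_1,n_2,n_3))$ one can find, for every order and every column $y$, the first $x$ with $V[x,y]=1$, or report that there is none.
\end{lemma}
\begin{proof}
Cut each order into at most $t$ intervals of length at most $\lceil n_2/t\rceil$. Multiply the matrix of all their indicator vectors by $V$. For each order and column, locate the first interval with a positive count and scan it.
\end{proof}

\section{Basic Two-Step Decoding}\label{sec:decode}
We may assume that all costs are finite. Indeed, let $Q$ exceed the absolute value of every finite input cost, and replace $\infty$ by $(4N+2)Q$. A state sequence has at most $2N+1$ cost terms, so it costs more than $(2N+1)Q$ exactly when it uses a replaced term.

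Give the trellis edge from $(i,x)$ to $(i+1,y)$ the cost $C[x,y]+c_{i+1}(y)$. For $i>s(i)$, the \emph{shortcut vector} $H_{i,p}$ lists the distances $H_{i,p}(x)$ from the vertices $(s(i),x)$ to $(i,p)$. Algorithm~\ref{alg:decode} consists of a \emph{shortcut step} (lines~\ref{ln:sample}--\ref{ln:short}) and a \emph{sweep step} (the remaining lines).

\begin{algorithm}[ht]
\small
\caption{Decode$(C,d_0,c_1,\ldots,c_N;\,L,X,g)$}\label{alg:decode}
\begin{algorithmic}[1]
\State For each $0\le i<N$, draw a multiset $S_i$ of $X$ independent uniform states.\label{ln:sample}
\State Compute $H_{i,p}$ for all $i<N$ with $i>s(i)$ and all $p\in S_i$.\label{ln:short}
\For{$s=0,L,\ldots,N-L$}
 \State $d_i(p)\gets\min_x\{d_s(x)+H_{i,p}(x)\}$ for all $s<i<s+L$ and $p\in S_i$.\label{ln:look}
 \State $u_i(y)\gets\min_{p\in S_i}\{d_i(p)+C[p,y]\}$ for all $s\le i<s+L$ and $y\in[n]$.\label{ln:thr}
 \State $F_i[x,J]\gets\min_{y\in J}\{C[x,y]-u_i(y)\}$ for all $s\le i<s+L$ and all tiles $(x,J)$.\label{ln:index}
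 \For{$i=s,\ldots,s+L-1$}
  \State $m\gets u_i$.
  \For{every tile $(x,J)$ with $d_i(x)+F_i[x,J]<0$}\label{ln:test}
   \State $m(y)\gets\min\{m(y),\,d_i(x)+C[x,y]\}$ for all $y\in J$.\label{ln:relax}
  \EndFor
  \State $d_{i+1}\gets m+c_{i+1}$.
 \EndFor
\EndFor
\State \textbf{return} $d_1,\ldots,d_N$.
\end{algorithmic}
\end{algorithm}

A tile is \emph{open} at layer $i$ if it passes the test in line~\ref{ln:test}.

\begin{lemma}\label{lem:decode}
Algorithm~\ref{alg:decode} always returns the vectors defined by~\eqref{eq:viterbi}. The expected number of open tiles at each layer is at most $n^2/X$.
\end{lemma}
\begin{proof}
Suppose that $d_s$ is correct. Every path from layer $0$ to a layer after $s$ crosses layer $s$, so line~\ref{ln:look} computes correct values. Hence $u_i(y)$ is one of the terms of the minimum in~\eqref{eq:viterbi}. Suppose also that $d_i$ is correct. A tile $(x,J)$ is open exactly when some $y\in J$ satisfies
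\begin{equation}\label{eq:beat}
 d_i(x)+C[x,y]<u_i(y).
\end{equation}
Thus line~\ref{ln:relax} examines every term smaller than $u_i(y)$, and $d_{i+1}$ is correct. The first assertion follows by induction.

Now fix $i$ and $y$. Sort the states by nondecreasing $d_i(x)+C[x,y]$, breaking ties by index. This order depends only on the input. The state of rank $j$ can satisfy~\eqref{eq:beat} only if $S_i$ misses the first $j$ states. The expected number of states that satisfy~\eqref{eq:beat} is therefore at most $\sum_{j=1}^n(1-j/n)^X\le n/(X+1)$. Each open tile contains its own pair $(x,y)$ satisfying~\eqref{eq:beat}, so summing over $y$ completes the proof.
\end{proof}

We next implement line~\ref{ln:short}. For a target $(i,p)$, let $h_j(x)$ be the distance from $(j,x)$ to $(i,p)$. Then $h_{i-1}(x)=C[x,p]+c_i(p)$, and
\[
 h_{j-1}(x)=\min_y\{h_j(y)+c_j(y)+C^T[y,x]\}\qquad\text{for }s(i)<j<i.
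\]
The right factor $C^T$ is the same for all targets and all layers. Stack the rows $h_j+c_j$ of all targets that have not yet reached their entry layer, each with its own current $j$. One min-plus product moves all of them one layer back. There are at most $NX$ targets, and at most $L$ products produce all the vectors $H_{i,p}=h_{s(i)}$.

In the sweep step, lines~\ref{ln:look} and~\ref{ln:thr} take $O(Xn)$ time per layer. For one block and one group $J$, line~\ref{ln:index} is the min-plus product of the $L\times|J|$ matrix $(-u_i(y))_{i,y}$ with the $|J|\times n$ submatrix of $C^T$ on the rows $J$. Testing all tiles takes $O(n^2/g)$ time per layer, and each open tile takes $O(g)$ more. By Lemma~\ref{lem:decode}, the total expected time is
\begin{equation}\label{eq:time}
 O\Bigl(L\cdot\MP(NX,n,n)+\frac NL\cdot\frac ng\cdot\MP(L,g,n)+N\Bigl(\frac{n^2}{g}+\frac{gn^2}{X}+Xn\Bigr)\Bigr).
\end{equation}
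In the parameter choices below we omit rounding up to integers, which affects only constant factors.

\subsection{General Transition Costs}
Suppose that $\MP(n,n,n)=O(n^{3-\delta})$ with $0<\delta\le1$, and recall that $\mu=\min\{N,n\}$. Choose
\[
 g=L=\mu^{\delta/(2+2\delta)},\qquad X=L^{1+\delta}.
\]
By~\eqref{eq:squares}, the first term of~\eqref{eq:time} is $O(Nn^2L^{2+\delta}/\mu^\delta)=O(Nn^2/L^\delta)$. The second term is $O(Nn^2/L^\delta)$ as well. For the last term, $n^2/g\le n^2/L^\delta$ and $gn^2/X=n^2/L^\delta$. Also $Xn\le n^2/L^\delta$, because $L^{1+2\delta}\le\mu^\delta\le n$. This gives our first main result.

\begin{theorem}\label{thm:viterbi}
Suppose that the min-plus product of real $n\times n$ matrices has a Las Vegas algorithm with expected time $O(n^{3-\delta})$, where $0<\delta\le1$. Then the decoding problem with $n$ states, $N$ observations and arbitrary costs in $\mathbb R\cup\{\infty\}$ has a Las Vegas algorithm with expected time
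\[
 O\bigl(Nn^2/\min\{N,n\}^{\delta^2/(2+2\delta)}\bigr).
\]
By Theorem~\ref{thm:av}, this holds unconditionally with $\delta=0.002$.
\end{theorem}

\begin{remark}
Let $C$ be the weight matrix of a digraph with zero-weight loops added, let $c_i=0$, and let $d_0$ be zero at a source and infinite elsewhere. Then $d_i$ lists the distances from the source using at most $i$ edges. Theorem~\ref{thm:viterbi} thus improves the $O(hn^2)$ time of $h$ Bellman--Ford rounds on dense graphs polynomially, for every $h=n^{\Omega(1)}$. Kociumaka and Polak~\cite{KoP23} showed that this would be impossible without truly subcubic APSP.
\end{remark}

\subsection{Transition Matrices with \texorpdfstring{$K$}{K} Distinct Entries}
In every min-plus product of Algorithm~\ref{alg:decode}, the right factor is a submatrix of $C^T$. Suppose that $C$ has $K$ distinct entries. Sort each row of the left factor in nondecreasing order. For each of the $K$ values, apply Lemma~\ref{lem:first} to the Boolean matrix marking that value in the right factor. This gives at most $K$ candidates for each output entry, and the best of them is the minimum. We may therefore replace $\MP$ in~\eqref{eq:time} by $\hO(K\cdot P)$. The running time becomes $\hO(K\Phi(N,n))$, where
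\begin{equation}\label{eq:Phi}
 \Phi(N,n)=\min_{L,X,g}\Bigl\{L\cdot P(NX,n,n)+\frac NL\cdot\frac ng\cdot P(L,g,n)+N\Bigl(\frac{n^2}{g}+\frac{gn^2}{X}+XL^2n\Bigr)\Bigr\}.
\end{equation}
We have enlarged $Xn$ to $XL^2n$ so that the same function serves in Section~\ref{sec:forward}.

\begin{lemma}\label{lem:balance}
The function $\Phi$ satisfies the following bounds.
\begin{enumerate}
\item For all $N$, $\Phi(N,n)=\hO(Nn^2/\mu^\kappa)$, where $\kappa=(3-\omega)^2/(14-2\omega)$.
\item Let $N=n^\nu$, let $0<\zeta\le\min\{\nu,0.1\}$, and put $r=\nu+4\zeta+4\zeta/(1-2\zeta)$. If $\omega(r)\le2+\nu-2\zeta$, then $\Phi(N,n)=\hO(Nn^{2-\zeta})$.
\item For all $N\ge n$, $\Phi(N,n)=\hO(Nn^{1.921})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\delta=3-\omega$, so that $\kappa=\delta^2/(8+2\delta)$. Choose $z=\mu^\kappa$, $g=z^{2/\delta}$, $L=g/z$ and $X=gz$. Then $LX=g^2$ and $g^4z^2=\mu^\delta$. For the first term of~\eqref{eq:Phi}, take $t=g^2z$ in~\eqref{eq:P}. The term is
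\[
 \hO\bigl(LNXtn^2/\mu^\delta+LNXn^2/t\bigr)=\hO(Nn^2/z).
\]
For the second term take $t=z$. Since $tL=g$ and $g^{2-\delta}=Lg/z$, we get $P(L,g,n)=\hO(Lgn/z)$, and the term is $\hO(Nn^2/z)$. Finally, $g\ge z$, $g/X=1/z$ and $XL^2=g^3/z\le n/z$, so the last term is $O(Nn^2/z)$.

(2) Put $\gamma=2\zeta/(1-2\zeta)\le1/4$, and choose $L=n^\zeta$, $g=n^\gamma$ and $X=n^{\gamma+\zeta}$. For the first term take $t=n^{\gamma+3\zeta}$, so that $tNX=n^r$. The term is $\hO(n^{\zeta+\omega(r)}+Nn^{2-\zeta})=\hO(Nn^{2-\zeta})$. For the second term take $t=L$. Since $2\zeta=\gamma/(1+\gamma)$, Theorem~\ref{thm:mm} gives $\omega(2\zeta,\gamma,1)=1+\gamma$. Thus $P(L,g,n)=\hO(gn)$, and the term is $\hO(Nn^{2-\zeta})$. The last term obeys the same bound because $\gamma\ge\zeta$ and $\gamma+4\zeta<1$.

(3) For $N=n$, apply (2) with $\zeta=0.079$, as in Table~\ref{tab:exponents}. For larger $N$, keep the same parameters and split the $NX$ rows in the first term into $\lceil N/n\rceil$ batches.
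\end{proof}

The bound $\omega\le9/4$ gives $\kappa\ge9/152>0.059$. The earlier bound $\omega<2.372$~\cite{VXXZ24} already gives $\kappa>0.042$.

\begin{table}[ht]
\centering\small
\begin{tabular}{c|cccc|cc}
$\nu=\log_nN$&$\zeta$&$r$&bound on $\omega(r)$&$2+\nu-2\zeta$&previous exponent&our exponent\\\hline
0.09&0.045&0.4678&2&2&2.09&\textbf{2.045}\\
0.25&0.065&0.8089&2.1180&2.120&2.25&\textbf{2.185}\\
0.5&0.072&1.1244&2.3468&2.356&2.5&\textbf{2.428}\\
1&0.079&1.6913&2.8392&2.842&3&\textbf{2.921}\\
2&0.084&2.7398&3.8311&3.832&4&\textbf{3.916}
\end{tabular}
\caption{Exponents of $n$ for likelihood with $B=n^{o(1)}$, and for decoding with $K=n^{o(1)}$. The middle columns verify the condition of Lemma~\ref{lem:balance}(2). The values of $r$ are rounded.}\label{tab:exponents}
\end{table}

The discussion above establishes the following.

\begin{theorem}\label{thm:few}
If $C$ has $K$ distinct entries, the decoding problem has a Las Vegas algorithm with expected time $\hO(K\Phi(N,n))$, for arbitrary initial and emission costs. For $N\ge n$ this is $\hO(KNn^{1.921})$.
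\end{theorem}

\section{Iterative Likelihood Computation}\label{sec:forward}
Multiply all input probabilities by $2^B$, which scales each $\alpha_i$ by a known power of two. From now on, the entries of $A$, $\alpha_0$ and $e_1,\ldots,e_N$ are arbitrary integers in $[0,2^B]$, and $B\ge3$. With $M_i=A\cdot\diag(e_i)$, recurrence~\eqref{eq:forward} reads $\alpha_{i+1}=\alpha_iM_{i+1}$. Set
\[
 \epsilon=2^{-B},\qquad R=\lceil\log_8(2N/\epsilon)\rceil,\qquad q=c\cdot\lceil B+\log_2(nN)\rceil,
\]
where $c$ is a sufficiently large integer constant. We compute with $q$-bit floats. In a successful run all numbers have absolute value at most $(n2^B)^{O(N)}$, so their exponents have $O(q)$ bits and each operation takes $\poly(q)$ time.

Algorithm~\ref{alg:forward} follows the outline of Algorithm~\ref{alg:decode}, but makes $R$ \emph{passes} over each block. Section~\ref{sec:products} implements lines~\ref{lf:short} and~\ref{lf:batch}. Section~\ref{sec:sparse} defines the thresholds, the candidates, the rule for opening tiles and the estimator $\Est_i$.

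\begin{algorithm}[ht]
\small
\caption{Forward$(A,\alpha_0,e_1,\ldots,e_N;\,L,X,g)$}\label{alg:forward}
\begin{algorithmic}[1]
\State For each $0\le i<N$, draw a multiset $S_i$ of $qX$ independent uniform states.
\State Compute approximate shortcut vectors $H_{i,p}$ for all $i<N$ and $p\in S_i$.\label{lf:short}
\State $v_0\gets\alpha_0$.
\For{$s=0,L,\ldots,N-L$}
 \State From $v_s$ and the shortcuts, compute thresholds and candidates for all $s\le i<s+L$.\label{lf:index}
 \State $v_i\gets0$ for all $s<i\le s+L$.
 \For{$\mathit{pass}=1,\ldots,R$}
  \State Compute $\hat v_{i+1}\approx v_iM_{i+1}$ for all $s\le i<s+L$ together.\label{lf:batch}
  \State $v'_s\gets v_s$.
  \For{$i=s,\ldots,s+L-1$}
   \State If $\mathit{pass}=1$, use $v'_i$ to determine and store the open tiles of layer $i$.\label{lf:open}
   \State $v'_{i+1}\gets\hat v_{i+1}+\Est_i(v'_i-v_i)$.\label{lf:step}
  \EndFor
  \State $v_i\gets v'_i$ for all $s<i\le s+L$.
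 \EndFor
\EndFor
\State \textbf{return} $v_1,\ldots,v_N$.
\end{algorithmic}
\end{algorithm}

We measure errors relative to the true forward vectors. For a real vector $f$, define
\[
 \|f\|_i=\inf\{\phi\ge0:\ |f(x)|\le\phi\,\alpha_i(x)\text{ for all }x\}.
\]
This quantity obeys the triangle inequality, and it is finite only if $f$ vanishes wherever $\alpha_i$ does. Since $M_{i+1}$ is nonnegative and maps $\alpha_i$ to $\alpha_{i+1}$,
\begin{equation}\label{eq:contract}
 \|fM_{i+1}\|_{i+1}\le\|f\|_i.
\end{equation}

\subsection{Products of Floating-Point Vectors}\label{sec:products}
The entries of our vectors may differ by exponentially large factors, so a direct application of fast matrix multiplication does not give entrywise relative accuracy. We use the fact that the other factor has short entries.

\begin{lemma}\label{lem:float}
Let $U$ be an $n_1\times n_2$ matrix of nonnegative $q$-bit floats, where $n_2\le n$. Let $V$ be an $n_2\times n_3$ matrix of integers in $[0,2^B]$. All entries of $UV$ can be computed to relative error $O(n2^{-q})$ in time $\hO(P(n_1,n_2,n_3))\cdot\poly(q)$.
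\end{lemma}
\begin{proof}
Let $t$ attain the minimum in~\eqref{eq:P}, and put $W=q+B+\lceil\log_2n\rceil$. A positive number has \emph{level} $\ell$ if it lies in $[2^{\ell W},2^{(\ell+1)W})$. Consider one row of $U$, and list its nonempty levels in decreasing order. A level is \emph{large} if it has more than $n_2/t$ entries. Each large level forms a bucket by itself. Each maximal run of other levels is cut greedily into buckets of whole levels, a bucket being closed once it has at least $n_2/t$ entries. This gives at most $3t+1$ buckets, and those of the second kind have at most $2n_2/t$ entries.

We create one integer row for each bucket, with zeros outside the bucket. For a large level $\ell$, the row holds the entries multiplied by $2^{q-\ell W}$. These are integers below $2^{W+q}$. For any other bucket, the row is its indicator vector. Multiply all the $O(tn_1)$ rows by $V$ exactly.

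Fix a row of $U$ and a column $y$. The integer product shows which buckets contribute a positive amount to this entry of $UV$. If none does, output zero. Otherwise, add the contributions of the first such bucket and of the bucket immediately after it, if there is one. The contribution of a large level is read from the integer product. Any other contribution is summed directly in $O(n_2/t)$ operations. Since all terms are nonnegative, rounding causes relative error $O(n2^{-q})$.

It remains to bound the omitted buckets. The first contributing bucket contains an entry $z$ at a position $x$ with $V[x,y]\ge1$, so the true sum is at least $z$. All entries beyond the next bucket are at least two levels below $z$, and hence are smaller than $2^{-W}z$. Together they contribute at most $n2^B2^{-W}z\le2^{-q}z$.
\end{proof}

In this section the shortcut vector $H_{i,p}$ is column $p$ of $M_{s(i)+1}\cdots M_i$, where an empty product is the identity. Written as a row, it equals $h_{s(i)}$, where $h_i$ is the $p$th unit vector and $h_{j-1}=(h_j\circ e_j)A^T$. As in Section~\ref{sec:decode}, we advance all targets together. Thus line~\ref{lf:short} consists of at most $L$ applications of Lemma~\ref{lem:float} with at most $qNX$ rows. All quantities are nonnegative, so the accumulated relative error is $O(Ln2^{-q})$.

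For line~\ref{lf:batch}, stack the $L$ vectors $v_i$ and split the inner dimension into the groups. Apply Lemma~\ref{lem:float} to each group, add the results, and multiply entrywise by the vectors $e_{i+1}$. We will show that the vectors $v_i$ are nonnegative. Therefore $\hat v_{i+1}$ has entrywise relative error $O(n2^{-q})$.

\subsection{A Sparse Estimator}\label{sec:sparse}
Fix a layer $i<N$. The \emph{terms} of column $y$ are the $n$ numbers $\alpha_i(x)A[x,y]$, and we denote their sum by $Z_i(y)$. Let $\tau_i(y)$ be the $q$th largest of the $qX$ terms with $x\in S_i$, counted with multiplicity.

\begin{lemma}\label{lem:quantile}
With probability at least $1-2Nne^{-q/6}$, the following hold for all $i$ and $y$.
\begin{enumerate}
\item $\tau_i(y)\le(2X/n)\,Z_i(y)$.
\item At most $2n/X$ terms of column $y$ are strictly larger than $\tau_i(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
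Rank the terms in nonincreasing order, breaking ties by index. This order depends only on the input. Let $j$ be the $q$th smallest sampled rank, so that $\tau_i(y)$ is the term of rank $j$.

The expected number of samples with rank at most $n/(2X)$ is at most $q/2$. By Chernoff's bound, $j>n/(2X)$ except with probability $e^{-q/6}$. Since $j\,\tau_i(y)\le Z_i(y)$, this gives (1).

Assertion (2) is trivial if $2n/X\ge n$. Otherwise the expected number of samples with rank at most $\lceil2n/X\rceil$ is at least $2q$. So $j\le\lceil2n/X\rceil$ except with probability $e^{-q/4}$, and then at most $j-1\le2n/X$ terms exceed $\tau_i(y)$. A union bound over $i$ and $y$ finishes the proof.
\end{proof}

For the rest of the analysis we fix samples $S_i$ with these two properties.

Line~\ref{lf:index} estimates $\alpha_i(p)$, for each $p\in S_i$, by the inner product of $v_s$ with the computed vector $H_{i,p}$. It multiplies these estimates by $A[p,y]$ and takes the $q$th largest result as the \emph{threshold} $\tilde\tau_i(y)$. Suppose that $\|v_s-\alpha_s\|_s\le1/8$. By~\eqref{eq:contract} and the accuracy of the shortcuts, every sampled term is then estimated within a factor of two. The same holds for their order statistics, so
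\begin{equation}\label{eq:tau}
 \tau_i/2\le\tilde\tau_i\le2\tau_i.
\end{equation}

Next consider a tile $(x,J)$ and an integer $0\le j\le B$. Among the states $y\in J$ with $2^j\le A[x,y]<2^{j+1}$, if there are any, choose one with the smallest $\tilde\tau_i(y)$. The chosen states, at most $B+1$ in number, are the \emph{candidates} of the tile at layer $i$. For fixed $J$ and $j$, one application of Lemma~\ref{lem:first} finds them for all $x$ and all $L$ layers of the block. Its $L$ orders are those of the thresholds on $J$, and it takes $\hO(P(L,g,n))$ time.

\begin{definition}
In line~\ref{lf:open}, a tile $(x,J)$ is declared \emph{open} at layer $i$ if one of its candidates $y$ satisfies $v'_i(x)A[x,y]>4\tilde\tau_i(y)$. Otherwise it is \emph{closed}. These comparisons are performed exactly.
\end{definition}

\begin{lemma}\label{lem:tiles}
Suppose that~\eqref{eq:tau} holds, and that $\alpha_i/2\le v'_i\le2\alpha_i$ in the first pass. Then at most $2n^2/X$ tiles are open at layer $i$. For every closed tile $(x,J)$ and every $y\in J$,
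\begin{equation}\label{eq:light}
 \alpha_i(x)A[x,y]\le\theta Z_i(y),\qquad\text{where }\theta=64X/n.
\end{equation}
\end{lemma}
\begin{proof}
If a candidate $y$ opens $(x,J)$, then $\alpha_i(x)A[x,y]\ge v'_i(x)A[x,y]/2>2\tilde\tau_i(y)\ge\tau_i(y)$. By Lemma~\ref{lem:quantile}(2), there are at most $2n^2/X$ such pairs $(x,y)$.

Let $(x,J)$ be closed, and let $y\in J$ have $A[x,y]>0$. Some candidate $y'$ satisfies $A[x,y]\le2A[x,y']$ and $\tilde\tau_i(y')\le\tilde\tau_i(y)$. Hence
\[
 \alpha_i(x)A[x,y]\le4v'_i(x)A[x,y']\le16\tilde\tau_i(y')\le16\tilde\tau_i(y)\le32\tau_i(y).
\]
Now apply Lemma~\ref{lem:quantile}(1).
\end{proof}

We can now define the estimator. Put
\[
 \eta=\frac1{32L},\qquad w=\max\Bigl\{1,\Bigl\lfloor\frac{n}{2^{18}qXL^2}\Bigr\rfloor\Bigr\},
\]
and partition $[n]$ into $\lceil n/w\rceil=O(qXL^2)$ intervals of size at most $w$. Each call to $\Est_i$ draws a fresh uniform state $x_I$ from every interval $I$, independently. On a vector $f$, whose entries may have either sign, it returns
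\begin{equation}\label{eq:est}
 \Est_i(f)(y)=e_{i+1}(y)\Biggl(\ \sum_{x:\ (x,J(y))\text{ open}}f(x)A[x,y]\ +\sum_{I:\ (x_I,J(y))\text{ closed}}|I|\,f(x_I)A[x_I,y]\Biggr).
\end{equation}
Under the hypotheses of Lemma~\ref{lem:tiles}, a call takes $O(gn^2/X+qXL^2n)$ operations. The next lemma concerns the exact value of~\eqref{eq:est}. We account for rounding afterwards.

\begin{lemma}\label{lem:est}
Fix a vector $f$ with $\|f\|_i<\infty$ and a set of closed tiles satisfying~\eqref{eq:light}. With probability at least $1-2ne^{-q}$,
\begin{equation}\label{eq:good}
 \|\Est_i(f)-fM_{i+1}\|_{i+1}\le\eta\|f\|_i.
\end{equation}
\end{lemma}
\begin{proof}
If $w=1$ the estimator is exact, so assume that $w>1$. Fix $y$, and write $\phi=\|f\|_i$ and $Z=Z_i(y)$. If $\phi Z=0$, every $f(x)A[x,y]$ vanishes and there is no error at $y$. Otherwise, let $\xi_x=f(x)A[x,y]$ if $(x,J(y))$ is closed, and let $\xi_x=0$ if it is open. We have $|\xi_x|\le\theta\phi Z$ and $\sum_x|\xi_x|\le\phi Z$.

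The second sum in~\eqref{eq:est} is the sum of the independent variables $Y_I=|I|\,\xi_{x_I}$, and its expectation is $\sum_x\xi_x$. Moreover,
\[
 |Y_I-\mathbb EY_I|\le2w\theta\phi Z,\qquad
 \sum_I\operatorname{Var}Y_I\le w\sum_x\xi_x^2\le w\theta\phi^2Z^2.
\]
By Bernstein's inequality, a deviation larger than $\eta\phi Z$ has probability at most
\[
 2\exp\Bigl(-\frac{\eta^2}{2w\theta+\frac43w\theta\eta}\Bigr)
 \le2\exp\Bigl(-\frac{\eta^2}{4w\theta}\Bigr)
 =2\exp\Bigl(-\frac{n}{2^{18}XL^2w}\Bigr)\le2e^{-q}.
\]
Since $e_{i+1}(y)Z=\alpha_{i+1}(y)$, a union bound over $y$ gives~\eqref{eq:good}.
\end{proof}

\subsection{Analysis of the Iterative Algorithm}
Consider a block with entry layer $s$, and suppose that $\|v_s-\alpha_s\|_s\le1/8$. Let
\[
 \bar\alpha_i=v_sM_{s+1}\cdots M_i\qquad(s\le i\le s+L)
\]
be the exact trajectory that starts at the computed vector $v_s$. By~\eqref{eq:contract},
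\begin{equation}\label{eq:entry}
 \|\bar\alpha_i-\alpha_i\|_i\le\|v_s-\alpha_s\|_s\le1/8.
\end{equation}
We show that the passes converge to $\bar\alpha$. In particular, the error inherited from earlier blocks is not amplified.

\begin{lemma}\label{lem:pass}
Consider pass $j$ of the block, where $1\le j\le R$, and put $E=2\cdot8^{-(j-1)}$. Suppose that every call to the estimator in this block, up to the computation of $v'_i$ in this pass, satisfies~\eqref{eq:good}. Then
\[
 \|v'_i-\bar\alpha_i\|_i\le\frac{i-s}{L}\cdot\frac E8
 \qquad\text{and}\qquad \alpha_i/2\le v'_i\le2\alpha_i.
\]
\end{lemma}
\begin{proof}
The second assertion follows from the first and~\eqref{eq:entry}, since $E/8+1/8<1/2$. We prove the first by induction on $j$ and, within a pass, on $i$.

At the start of the pass, every layer $i$ of the block satisfies $\|v_i-\bar\alpha_i\|_i\le E$ and $0\le v_i\le2\alpha_i$. For $j>1$ this is the induction hypothesis. For $j=1$ it holds because $v_s=\bar\alpha_s$, the other $v_i$ are zero, and $\|\bar\alpha_i\|_i\le9/8$. In particular, line~\ref{lf:batch} receives nonnegative vectors.

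The claim is trivial for $i=s$. Assume it for some $i<s+L$, and let $f=v'_i-v_i$. Then $\|f\|_i\le2E$. Also $|f|\le2\alpha_i$, since both vectors lie between $0$ and $2\alpha_i$. Using $v_iM_{i+1}+fM_{i+1}=v'_iM_{i+1}$, we can write the outcome of line~\ref{lf:step} as
\begin{equation}\label{eq:identity}
 v'_{i+1}-\bar\alpha_{i+1}=(v'_i-\bar\alpha_i)M_{i+1}+\bigl(\Est_i(f)-fM_{i+1}\bigr)+\rho,
\end{equation}
where $\rho$ collects the numerical errors of lines~\ref{lf:batch} and~\ref{lf:step}.

The error of $\hat v_{i+1}(y)$ is $O(n2^{-q})\,\alpha_{i+1}(y)$. Line~\ref{lf:step} forms a sum of at most $2n+1$ terms for entry $y$, each subject to a constant number of roundings besides the additions. The absolute values of these terms add up to $O(w)\,\alpha_{i+1}(y)$, and $w\le n$. Consequently
\[
 \|\rho\|_{i+1}=O(n^22^{-q})\le\frac{\epsilon}{16LN}\le\frac{E}{16L}.
\]
The first inequality holds by the choice of $q$. The second holds because $j\le R$ implies $E\ge\epsilon/N$. By~\eqref{eq:contract}, \eqref{eq:good} and~\eqref{eq:identity},
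\[
 \|v'_{i+1}-\bar\alpha_{i+1}\|_{i+1}\le\|v'_i-\bar\alpha_i\|_i+2\eta E+\frac{E}{16L}
 =\|v'_i-\bar\alpha_i\|_i+\frac{E}{8L}.
\]
This completes the induction.
\end{proof}

\textbf{Accuracy.}
As long as all calls satisfy~\eqref{eq:good}, the last pass of a block ends with $\|v_i-\bar\alpha_i\|_i\le2\cdot8^{-R}\le\epsilon/N$. Together with~\eqref{eq:entry}, this gives
\[
 \|v_i-\alpha_i\|_i\le\|v_s-\alpha_s\|_s+\epsilon/N\qquad(s<i\le s+L).
\]
We start with $v_0=\alpha_0$, and there are at most $N$ blocks. By induction, every entry vector has error at most $\epsilon\le1/8$, as we assumed, and every returned vector satisfies $\|v_i-\alpha_i\|_i\le\epsilon$.

\textbf{Failure Probability.}
Consider a call to $\Est_i$, and condition on any history in which all earlier calls satisfied~\eqref{eq:good}. The preceding paragraph gives~\eqref{eq:tau} for the current block. By Lemma~\ref{lem:pass}, the vector $v'_i$ that determined the open tiles in the first pass lay between $\alpha_i/2$ and $2\alpha_i$. Note that this vector was computed before any call to $\Est_i$. Lemma~\ref{lem:tiles} therefore gives~\eqref{eq:light}. The history fixes the tiles and the argument $f$, which has finite norm, while the states $x_I$ are fresh. So Lemma~\ref{lem:est} applies to this call.

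There are $RN$ calls. Including the event of Lemma~\ref{lem:quantile}, the total failure probability is at most $2Nne^{-q/6}+2RNne^{-q}\le1/(10nN)$. We abort any run that exceeds the time bound below or passes a negative entry to line~\ref{lf:batch}. This does not affect successful runs.

\textbf{Running Time.}
We suppress factors of $n^{o(1)}$ and $\poly(q)$, including the number $R=O(q)$ of passes. The shortcuts take $L\cdot P(NX,n,n)$ time. The candidates and line~\ref{lf:batch} take $(n/g)\cdot P(L,g,n)$ time per block. In each layer, the thresholds take $Xn$ time, testing the tiles takes $n^2/g$, and the estimator takes $gn^2/X+XL^2n$. These costs add up to the expression minimized in~\eqref{eq:Phi}. With Lemma~\ref{lem:balance}, we obtain our second main result.

\begin{theorem}\label{thm:forward}
Let an $n$-state HMM with $B$-bit fixed-point probabilities and a sequence of $N$ observations be given. A randomized algorithm computes all entries of $\alpha_1,\ldots,\alpha_N$ in floating-point form to relative error $2^{-B}$, with probability at least $1-1/(10nN)$, in time $\hO(\Phi(N,n))\cdot\poly(B)$. This time is
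\[
 \hO\bigl(Nn^2/\min\{N,n\}^{(3-\omega)^2/(14-2\omega)}\bigr)\cdot\poly(B)
\]
for all $N$, and it is $\hO(Nn^{1.921})\cdot\poly(B)$ for $N\ge n$.
\end{theorem}

\begin{cor}
Within the same time bound, and with probability at least $1-1/(5nN)$, one can compute the likelihood to relative error $2^{-B}$. If it is nonzero, one also obtains all $Nn$ posterior probabilities that the state at time $i$ is $y$, to the same relative error.
\end{cor}
\begin{proof}
The likelihood is $\Lambda=\sum_y\alpha_N(y)$, up to the known scaling. Put $\beta_N=e_N$ and $\beta_{i-1}=(\beta_iA^T)\circ e_{i-1}$ for $1<i\le N$. This is an instance of~\eqref{eq:forward} with the matrix $A^T$ and the observations reversed. Our analysis used only that the inputs are integers in $[0,2^B]$, so it applies to this instance too. The posterior probability of state $y$ at time $i$ is $\alpha_i(y)\beta_i(y)/(e_i(y)\Lambda)$ when $e_i(y)>0$, and is zero otherwise. These formulas involve no subtraction, so running Algorithm~\ref{alg:forward} twice with $B+O(1)$ in place of $B$ gives the required accuracy.
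\end{proof}

\end{document}
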